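\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\vv}{\mathrm v}
\newcommand{\ww}{\mathrm w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E^1_{\T}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
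\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Autr}{\mathrm{Aut}_{\rm red}}
\newcommand{\eps}{\varepsilon}
\newcommand{\slope}[1]{\Big\langle #1\Big\rangle}

\begin{document}

\title[Weighted scalar curvature and weighted K-stability]{Sharp bounds for the weighted scalar curvature and weighted K-stability of K\"ahler classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\Scal_\vv=\ww$ for torus invariant metrics in an arbitrary K\"ahler class, with arbitrary smooth weights $\vv>0$ and $\ww$. For every $1\le p\le\infty$, we compute the infimum of the $L^p$ norm of $(\Scal_\vv-\ww)/\vv$ in terms of the weighted Futaki invariants of smooth K\"ahler test configurations with reduced central fibre. In particular, Lahdili's weighted K-semistability holds exactly when the equation can be solved up to an arbitrarily small uniform error.

We also show that an exact solution exists if and only if the class is uniformly weighted K-stable relative to a maximal torus. This is the Yau--Tian--Donaldson correspondence for transcendental classes, with automorphisms and with weights. Uniformity cannot be dropped: there is a toric K\"ahler surface which is K-stable on all equivariant K\"ahler test configurations of the above kind and has no metric of constant scalar curvature.
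\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$, $\alpha$ a K\"ahler class, and $\T\subset\Autr(X)$ a real torus with momentum polytope $\mathrm P\subset\mathfrak t^*$. Given smooth functions $\vv>0$ and $\ww$ on $\mathrm P$, Lahdili \cite{Lah19} calls a $\T$-invariant K\"ahler metric $\omega\in\alpha$, with momentum map $m_\omega$, a \emph{$(\vv,\ww)$-cscK metric} if
\begin{equation}\label{main}
\Scal_\vv(\omega)=\ww(m_\omega).
\end{equation}
Extremal metrics, K\"ahler--Ricci solitons and extremal Sasaki metrics are special cases. We have absorbed the constant $c_{\vv,\ww}(\alpha)$ of \cite{Lah19} into $\ww$, and we assume throughout that the two sides of \eqref{main} have the same integral. This cohomological condition is part of the definition of semistability in \cite{Lah19}. Put
\[
R(\omega)=\frac{\Scal_\vv(\omega)-\ww(m_\omega)}{\vv(m_\omega)},\qquad \nu_\omega=\vv(m_\omega)\,\omega^{[n]},\qquad \omega^{[n]}=\frac{\omega^n}{n!},
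\]
and scale $(\vv,\ww)$ so that $\nu_\omega$ has mass one.

In this paper, a \emph{test configuration} is a smooth $\T$-compatible K\"ahler test configuration $(\cX,\cA)$ for $(X,\alpha)$ with reduced central fibre $X_0$. We write $\cF(\cX,\cA)$ for its $(\vv,\ww)$-Futaki invariant, normalized as in \eqref{slope} below. The main result of \cite{Lah19} (Theorem 2 there) says that if $\alpha=2\pi c_1(L)$ contains a solution of \eqref{main}, then $(X,\alpha)$ is \emph{$(\vv,\ww)$-K-semistable}, that is, $\cF\ge0$ on all test configurations.

Our first result replaces this implication by an identity. Let $\Omega\in\cA$ be an invariant K\"ahler form, and $h$ a Hamiltonian for the circle action of the test configuration. Using the probability measure $\vv(m_\Omega)\Omega^{[n]}$ on $X_0$, define
\[
\|(\cX,\cA)\|_q=\min_{\lambda\in\R}\|h-\lambda\|_{L^q(X_0)},\qquad
\|(\cX,\cA)\|_\T=\min_{\ell\in\Aff}\|h-\ell(m_\Omega)\|_{L^1(X_0)},
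\]
where $\Aff$ is the space of affine functions on $\mathfrak t^*$. These are the weighted forms of the norms of Donaldson \cite{Do05} and Hisamoto \cite{His16}.

\begin{thm}\label{thm1}
Let $\alpha,\T,\vv,\ww$ be arbitrary, $1\le p\le\infty$ and $1/p+1/q=1$. Then
\[
\inf_{\omega}\|R(\omega)\|_{L^p(\nu_\omega)}
=\max\Big\{0,\ \sup_{(\cX,\cA)}\frac{-\cF(\cX,\cA)}{\|(\cX,\cA)\|_q}\Big\}.
\]
The infimum is over smooth $\T$-invariant K\"ahler metrics in $\alpha$, and the supremum is over test configurations of non-zero norm. Those of norm zero have $\cF\ge0$.
\end{thm}

The case $p=\infty$ gives Lahdili's theorem together with a converse.

\begin{cor}
$(X,\alpha)$ is $(\vv,\ww)$-K-semistable if and only if, for every $\eps>0$, there is a $\T$-invariant K\"ahler metric $\omega\in\alpha$ with $\sup_X|\Scal_\vv(\omega)-\ww(m_\omega)|<\eps$.
\end{cor}

Our second result characterizes the existence of an exact solution.

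\begin{thm}\label{thm2}
Let $\alpha,\vv,\ww$ be arbitrary and let $\T\subset\Autr(X)$ be a maximal torus. The following are equivalent:
\begin{enumerate}
\item $\alpha$ contains a $(\vv,\ww)$-cscK metric;
\item there is $\delta>0$ such that $\cF(\cX,\cA)\ge\delta\|(\cX,\cA)\|_\T$ for every test configuration.
\end{enumerate}
\end{thm}

Maximality is no restriction, since every solution of \eqref{main} is invariant under a maximal torus (see Section \ref{s:proofs}). If $\alpha/2\pi$ is rational, both theorems remain true when only rational classes $\cA/2\pi$ are allowed.

It is natural to ask whether (ii) can be weakened to $(\vv,\ww)$-K-stability as defined in \cite{Lah19}, which has no uniformity but allows irrational classes $\cA$. The answer is negative, already without weights.

\begin{thm}\label{thm3}
There is a smooth toric surface $(X,\T)$ with a K\"ahler class $\alpha$ containing no cscK metric, such that, for $\vv=1$ and $\ww$ constant, every test configuration has $\cF\ge0$, with equality only for products.
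\end{thm}

Let us compare these statements with earlier work.

\smallskip
The integrality of $\alpha$ was removed from Lahdili's theorem in \cite{Lah23}, and Apostolov--Jubert--Lahdili \cite{AJL} proved that existence implies coercivity of the weighted Mabuchi energy. Following Chen--Cheng \cite{CC}, the converse was obtained in \cite{DJL,HL} for log-concave $\vv$, and by Jubert--Pan \cite{JP} in general. For $\alpha=2\pi c_1(L)$, the uniform weighted correspondence results from the work of Li \cite{Li}, Boucksom--Jonsson \cite{BJ}, Trusiani \cite{Tr1} and \cite{JP}; see also \cite{DZ}. For transcendental $\alpha$, Trusiani \cite{Tr2}, building on \cite{MW}, proved it for cscK metrics when $\Autr(X)$ is trivial. He left open the cases of automorphisms and of weights. Theorem \ref{thm2} settles both.

\smallskip
For $p=2$, $\vv=1$, $\ww$ constant and $\alpha$ integral, Theorem \ref{thm1} is Donaldson's conjecture on the Calabi functional \cite{Do05}, recently proved by Hisamoto \cite{His}. Xia \cite{Xia} had proved a version with geodesic rays and finite energy potentials. K.~Zhang \cite{Zh} relates the unweighted $L^p$ Calabi energies to optimal destabilizing rays. We know of no earlier version of Theorem \ref{thm1} with non-constant $\vv$, or with test configurations of a transcendental class.

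\smallskip
Liu \cite{Liu} has given a polarized fivefold which is K-polystable and not cscK. Tian--Zhang \cite{TZ} observed that an irrationally polarized test configuration detects this example, and asked whether such configurations repair the conjecture. Theorem \ref{thm3} shows that they do not for equivariant test configurations of general K\"ahler classes. Our class is not claimed to be rational, so the polarized question is not decided here.

\smallskip
Two ideas in the proofs have close precedents. We produce smooth metrics by applying degree theory to a proximal equation for the Mabuchi energy, as Hisamoto \cite{His} does for $p=2$. We approximate geodesic rays by multiplier ideals while controlling the entropy, as Trusiani \cite{Tr1,Tr2} does; the Wronskian estimate in Appendix \ref{s:bergman} plays the role of his discrepancy bound. Our argument works directly on rays and uses no non-Archimedean pluripotential theory. This is what allows it to handle weights, automorphisms and transcendental classes together.

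\subsection{Outline of the paper}
Section \ref{s:mab} collects facts on the weighted Mabuchi energy. Section \ref{s:degree} turns a lower bound for this energy into a smooth metric with small $R$. Section \ref{s:tc} approximates geodesic rays by test configurations. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s:proofs}, and Theorem \ref{thm3} in Section \ref{s:toric}. The appendices contain the a priori estimates and the Bergman kernel construction.

\section{The $(\vv,\ww)$-Mabuchi energy along geodesics}\label{s:mab}

Fix an invariant K\"ahler form $\omega\in\alpha$, and let $\cK$ be the space of smooth invariant potentials $\phi$ with $\omega_\phi=\omega+dd^c\phi>0$, where $dd^c=2i\partial\bar\partial$. We write $m_\phi=m_\omega+d^c\phi$, $\nu_\phi$ and $R(\phi)$ for the objects attached to $\omega_\phi$. For an invariant closed $(1,1)$-form $\chi$ with momentum map $m_\chi$, put
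\[
\Lambda_\phi\chi=\tr_\phi\chi+\langle(d\log\vv)(m_\phi),m_\chi\rangle,\qquad
L_\phi f=\Lambda_\phi dd^cf,\qquad F_\phi=\log\frac{\nu_\phi}{\omega^{[n]}},
\]
where $m_{dd^cf}=d^cf$. On invariant functions $\int fL_\phi g\,d\nu_\phi=-\int\langle df,dg\rangle_\phi\,d\nu_\phi$, and the variation of $\nu_\phi$ is $(L_\phi\dot\phi)\nu_\phi$. The functionals $E_\ww$, $E^\chi_\vv$ and $\cM$ vanish at $0$ and have differentials
\[
\int\dot\phi\,\ww(m_\phi)\omega_\phi^{[n]},\qquad\int\dot\phi\,\Lambda_\phi\chi\,d\nu_\phi,\qquad-\int\dot\phi\,R(\phi)\,d\nu_\phi .
\]
We write $E=E_1$. The Mabuchi energy $\cM$ is invariant under adding constants. By \cite[Thm.~5]{Lah19}, $\cM=\cH+\cG$, where $\cH(\phi)=\int F_\phi\,d\nu_\phi$ and $\cG=E_\ww-2E_\vv^{\Ric(\omega)}-\cH(0)$. Equivalently,
\begin{equation}\label{R}
R(\phi)=-L_\phi F_\phi+2\Lambda_\phi\Ric(\omega)-(\ww/\vv)(m_\phi).
\end{equation}

Let $\cE$ be the space of invariant $\omega$-psh functions of finite energy, with Darvas' distance $d_1$. A path $(u_t)$ is a \emph{subgeodesic} if $u_{-\log|\tau|}(x)$ is $\omega$-psh in $(x,\tau)$. The \emph{geodesic} between two points is the upper envelope of the subgeodesics lying below them at the endpoints. We use the following known facts.

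\smallskip
(P1) \cite{Dar,BDL} Geodesics depend monotonically and $d_1$-continuously on their endpoints. The energy $E$ is affine on geodesics and convex on subgeodesics. If $P(u,u')$ is the largest $\omega$-psh function below $u$ and $u'$, then $d_1(u,u')=E(u)+E(u')-2E(P(u,u'))$. Moreover,
\begin{equation}\label{E}
E(u')-E(u)=\frac1{(n+1)!}\sum_{j=0}^n\int(u'-u)\,\omega_u^j\wedge\omega_{u'}^{n-j}\le\int(u'-u)\,\omega_u^{[n]}.
\end{equation}

(P2) \cite[\S1.2]{BJT} If $u,u',u_1,\dots,u_n$ lie in the $d_1$-ball of radius $\rho$ about $0$, then, with $\gamma=2^{-n}$,
\[
\int|u-u'|\,\omega_{u_1}\wedge\dots\wedge\omega_{u_n}\le C\,d_1(u,u')^\gamma\rho^{1-\gamma}.
\]

(P3) \cite{Lah23}, \cite[\S6]{AJL} The objects $\nu_u$, $E_\vv$, $\cG$ extend continuously to $\cE$, and $(\inf\vv)\,\omega_u^{[n]}\le\nu_u\le(\sup\vv)\,\omega_u^{[n]}$. With $\cH(u)$ the entropy of $\nu_u$, the sum $\cM=\cH+\cG$ is lower semicontinuous and convex on geodesics. If a geodesic $(u_s)_{s\in[0,1]}$ joins $\phi,\phi'\in\cK$, then $\cM(\phi')-\cM(\phi)\ge-\int\dot u_0R(\phi)\,d\nu_\phi$.

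(P4) \cite{BBEGZ} A $d_1$-bounded set on which $\cH$ is bounded is relatively compact.

\smallskip
Integrating the differential of $\cG$ along affine segments, we see that $|\cG(u)-\cG(u')|$ obeys the bound in (P2) for $\rho\ge1$. In particular $|\cG(u)|\le C(1+d_1(0,u))$.

For $u\in\cE$, let $(u_s)_{s\in[0,1]}$ be the geodesic from $0$ to $u$, and put $\eta(u)=\dot u_0=\inf_{s>0}u_s/s$. For $\phi\in\cK$, put also $\theta(\phi)=\dot u_1$. Norms of $\eta(u)$ are taken with respect to $\nu_0$, and norms of $\theta(\phi)$ with respect to $\nu_\phi$.

\begin{lem}\label{l:tangent}
\begin{enumerate}
\item For $\phi\in\cK$ we have $\phi\le\theta(\phi)\le\sup\phi$. The law of $\theta(\phi)$ under $\nu_\phi$ equals the law of $\eta(\phi)$ under $\nu_0$, and its mean is $E_\vv(\phi)$. Moreover,
\begin{equation}\label{sub}
-\int\eta(\phi)R(0)\,d\nu_0\le\cM(\phi)\le-\int\theta(\phi)R(\phi)\,d\nu_\phi .
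\end{equation}
\item The map $\eta:\cE\to L^1(\nu_0)$ is increasing and Lipschitz. It satisfies $\eta(u+c)=\eta(u)+c$, $\eta(u_s)=s\eta(u)$ and $d_1(0,u)=\int|\eta(u)|\,\omega^{[n]}$.
\item If $\eta(u)\le0$ almost everywhere, then $u\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The bounds follow from $\phi-(1-s)\sup\phi\le u_s\le s\phi$, and \eqref{sub} follows from (P3). By \cite{Chen}, the geodesic is the $C^1$ limit of smooth invariant paths with the same endpoints solving
\begin{equation}\label{epsgeo}
(\ddot\phi-|d\dot\phi|^2_\phi)\,\omega_\phi^n=\eps\,\omega^n.
\end{equation}
Along these, $\frac d{ds}\int f(\dot\phi)d\nu_\phi=\int f'(\dot\phi)(\ddot\phi-|d\dot\phi|^2)d\nu_\phi=O(\eps)$ for smooth $f$. This gives the equality of laws, as in \cite{Ber}. Taking $f(x)=x$ gives the mean.

(ii) Being an infimum, $\eta$ is continuous along decreasing sequences. Hence $\int\eta(u)d\nu_0=E_\vv(u)$ on all of $\cE$. For $u\le u'$ we get
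\[
\|\eta(u')-\eta(u)\|_1=E_\vv(u')-E_\vv(u)\le(\sup\vv)\,d_1(u,u').
\]
For a general pair, compare with $P(u,u')$. The formula for $d_1$ is in \cite{Dar} for $u\in\cK$ and extends by continuity. The remaining claims follow from the definition.

(iii) By (ii), and by the formula for the mean with $\vv=1$, we have $d_1(0,u)=-E(u)$. Then (P1) gives $E(P(0,u))=E(u)$, so $u=P(0,u)$.
\end{proof}

The next lemma is the usual construction of a destabilizing ray, as in \cite{BBJ}.

\begin{lem}\label{l:ray}
Let $\phi_j\in\cK$ and $D_j\to\infty$ satisfy $d_1(0,\phi_j)\le CD_j$ and $\cM(\phi_j)\le(\mu+o(1))D_j$. A subsequence of the geodesics $(u_{j,t})_{t\in[0,D_j]}$ from $0$ to $\phi_j$ converges, for each $t$, to a geodesic ray $(u_t)$ with $\cM(u_t)\le\mu t$.
\end{lem}

\begin{proof}
By convexity, $\cM(u_{j,t})\le(\mu+o(1))t$. So $\cH(u_{j,t})$ is bounded for each $t$. Now use (P4), the Arzel\`a--Ascoli theorem, (P1) and lower semicontinuity.
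\end{proof}

For $\ell\in\Aff$, let $\ell\cdot\phi$ be the time one map of the flow $\dot\phi=\ell(m_\phi)$. This defines an action of $\Aff$ on $\cE$ by isometries, which lifts the action of $\T^{\mathbb C}$ on metrics. The paths $s\mapsto(s\ell)\cdot\phi$ are geodesics, so
\begin{equation}\label{orbit}
d_1(\phi,\ell\cdot\phi)=\int|\ell(m_\omega)|\,\omega^{[n]}\qquad(\phi\in\cK).
\end{equation}
The right-hand side is a norm on $\Aff$. We put $d_\T(u)=\inf_\ell d_1(0,\ell\cdot u)$.

\section{Metrics with almost optimal weighted scalar curvature}\label{s:degree}

We need the Chen--Cheng estimates in a form which assumes only pointwise bounds on $L_\phi F_\phi$. The proof is in Appendix \ref{s:apriori}.

\begin{prop}\label{p:apriori}
Let $\phi\in\cK$ satisfy $|\sup\phi|\le K$, $\cH(\phi)\le K$ and $L_\phi F_\phi\ge-K(1+\tr_\phi\omega)$. Then $\|\phi\|_\infty\le C(K)$. If also $L_\phi F_\phi\le K'(1+\tr_\phi\omega)$, then
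\[
\omega_\phi\ge C^{-1}\omega,\qquad\|\phi\|_{C^{3,a}}+\|F_\phi\|_{C^{1,a}}\le C,
\]
where $a\in(0,1)$ and $C$ depend only on $K,K'$ and the fixed data.
\end{prop}

The main result of this section is the following.

\begin{prop}\label{p:degree}
Let $1\le r<\infty$, let $r'$ be the conjugate exponent, and let $0\le c<c'$. Suppose that $\cM(\phi)\ge-c\|\eta(\phi)\|_r-C$ on $\cK$. Then there is $\phi\in\cK$ with
\[
\|R(\phi)\|_{L^{r'}(\nu_\phi)}<c',\qquad\cM(\phi)\le c'.
\]
\end{prop}

We shall solve $R(\phi)=\varrho(\phi)$, where $\varrho(\phi)$ is a smooth function almost dual to $\theta(\phi)$. Fix $c''\in(c,c')$ and an even integer $b>2n$. Let $\cU$ be the open set of invariant $\phi\in W^{3,b}(X)\subset C^2(X)$ with $\omega_\phi>0$. For $\phi\in\cU$, the left derivative $\theta(\phi)$ is a Borel function between $\phi$ and $\sup\phi$.

\begin{lem}\label{l:select}
There is a smooth map $\varrho$ on $\cU$, taking values locally in finite dimensional subspaces of $C^\infty(X)^\T$, such that
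\begin{gather}
\|\varrho(\phi)\|_{L^{r'}(\nu_\phi)}<c',\qquad\int\theta(\phi)\varrho(\phi)\,d\nu_\phi>c''\|\theta(\phi)\|_r-c',\label{rho1}\\
-c'(1+\|\phi\|_\infty)^{r-1}<\varrho(\phi)<c'(1+\max(\sup\phi,0))^{r-1}.\label{rho2}
\end{gather}
\end{lem}

\begin{proof}
We first show that $\theta$ is continuous from $\cU$ to the sup norm. Suppose $\omega_{\phi'}\ge(1-\delta)\omega_\phi$, and put $f=\phi'-(1-\delta)\phi$. If $u_s$ is the geodesic from $0$ to $\phi$, then $(1-\delta)u_s+f-(1-s)\sup f$ is a subgeodesic. It is nonpositive at $s=0$ and equals $\phi'$ at $s=1$. Hence $\theta(\phi')\le(1-\delta)\theta(\phi)+\sup f$. Exchanging $\phi$ and $\phi'$ proves continuity.

For a fixed $\phi$, the function $c''\,\mathrm{sgn}(\theta)|\theta|^{r-1}/\max(1,\|\theta\|_r)^{r-1}$ satisfies \eqref{rho1} and \eqref{rho2}. So does its image under the heat flow of $\omega$ for a short time, which is smooth and invariant. The conditions are open in $\phi$ and convex in $\varrho$. Since $b$ is even, $W^{3,b}$ is a separable space with a smooth norm, so $\cU$ has smooth partitions of unity \cite{BF}. We use one to patch the local choices.
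\end{proof}

\begin{proof}[Proof of Proposition \ref{p:degree}]
\emph{The homotopy.} Choose $A>0$ with $\chi=A\omega+2\Ric(\omega)-dd^cF_0\ge0$. Put
\begin{gather*}
R_0(\phi)=-L_\phi(F_\phi-F_0-A\phi),\qquad D(\phi)=E_\vv(\phi)-\int\phi\,d\nu_\phi,\\
\cM_0(\phi)=\int\log\frac{\nu_\phi}{\nu_0}\,d\nu_\phi+A\,D(\phi).
\end{gather*}
Then $d\cM_0(\dot\phi)=-\int\dot\phi R_0\,d\nu_\phi$. By \eqref{R}, $\cM_0-\cM=E^\chi_\vv+E_{\tilde\ww}$ for some smooth weight $\tilde\ww$. Along a smooth path, the computation in \cite[Lemma 4]{Lah19} gives
\[
\frac{d^2}{ds^2}(\cM_0-\cM)=\int(\ddot\phi-|d\dot\phi|^2)\Big(\Lambda_\phi\chi+\frac{\tilde\ww}{\vv}(m_\phi)\Big)d\nu_\phi+\int\langle\chi,d\dot\phi\wedge d^c\dot\phi\rangle_\phi\,d\nu_\phi .
\]
On the paths \eqref{epsgeo} this is at least $-C\eps$. Letting $\eps\to0$ and adding \eqref{sub}, we get
\begin{equation}\label{sub0}
\cM_0(\phi)\le-\int\theta(\phi)R_0(\phi)\,d\nu_\phi .
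\end{equation}
Also $D(\phi)=\int_0^1s\int|d\phi|^2_{s\phi}\,d\nu_{s\phi}\,ds$ is comparable to Aubin's functional $J(\phi)$, and $0\le\sup\phi-E_\vv(\phi)\le C(J(\phi)+1)$. As the entropy term in $\cM_0$ is nonnegative,
\begin{equation}\label{M0}
\cM_0\ge AD\ge0,\qquad d_1(0,\phi)\le C\big(\cM_0(\phi)+E_\vv(\phi)^2+1\big).
\end{equation}
For $s\in[0,1]$ and a large integer $k$, consider
\[
\Psi_s(\phi)=s\big(R(\phi)-\varrho(\phi)\big)+(1-s)\big(R_0(\phi)-E_\vv(\phi)\big)
\]
as a map from $\cU\cap W^{k+4,2}$ to the invariant functions in $W^{k,2}$. It is smooth. Its derivative is $-L_\phi^2$ plus a compact operator, so it is Fredholm of index zero. Its zeros are smooth by elliptic regularity.

\emph{Compactness.} If $\Psi_s(\phi)=0$, then \eqref{sub}, \eqref{sub0} and \eqref{rho1} give
\begin{equation}\label{key}
s\cM(\phi)+(1-s)\cM_0(\phi)\le s\big(c'-c''\|\theta(\phi)\|_r\big)-(1-s)E_\vv(\phi)^2 .
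\end{equation}
By the hypothesis on $\cM$, it follows that
\[
s(c''-c)\|\theta(\phi)\|_r+(1-s)\big(\cM_0(\phi)+E_\vv(\phi)^2\big)\le C.
\]
By Lemma \ref{l:tangent} and \eqref{M0}, $d_1(0,\phi)$ is bounded independently of $s$. Hence so are $\sup\phi$ and $E_\vv(\phi)$, and \eqref{key} bounds $\cH(\phi)$. The equation reads
\[
L_\phi F_\phi=-s\varrho(\phi)+O(1+\tr_\phi\omega).
\]
The upper bound in \eqref{rho2} and the first part of Proposition \ref{p:apriori} bound $\|\phi\|_\infty$. The lower bound in \eqref{rho2} then allows us to apply the second part.

Thus any sequence of zeros has a subsequence converging in $\cU$. Along it, $\varrho(\phi)$ is bounded in every $C^l$. Schauder estimates, applied alternately to the equations for $F_\phi$ and for $\phi$, give convergence in $C^\infty$. So the zero set $Z$ of $\Psi$ is compact.

\emph{Degree.} For $s=0$, \eqref{key} and \eqref{M0} force $D(\phi)=E_\vv(\phi)=0$, so $\phi=0$. The derivative of $\Psi_0$ there is $f\mapsto-L_0(L_0-A)f-\int f\,d\nu_0$, which is invertible.

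Suppose that $\Psi_1$ has no zero. Fredholm maps are locally proper, so $\Psi$ is proper on a closed neighbourhood $N$ of $Z$ disjoint from $\{s=1\}$. For a small regular value $y$, which exists by the Sard--Smale theorem \cite{Sm}, $\Psi^{-1}(y)\cap N$ is a compact one-dimensional manifold with exactly one boundary point. This is impossible. Hence $R(\phi)=\varrho(\phi)$ for some $\phi$, and \eqref{rho1} and \eqref{key} finish the proof.
\end{proof}

\section{Approximation of geodesic rays by test configurations}\label{s:tc}

\subsection{The potential of a test configuration}
Let $\G=\T\times\mathbb S^1$, and let $\tau=e^{-t+i\vartheta}$ be the coordinate on $\PP^1$. For a test configuration $(\cX,\cA)$ and a $\G$-invariant K\"ahler form $\Omega\in\cA$, write $\Omega=\omega+dd^c\Phi$ on $\cX\setminus X_0\cong X\times(\PP^1\setminus0)$. The restrictions $\phi_t\in\cK$ of $\Phi$ to the fibres $X_\tau$ form a subgeodesic, the \emph{potential} of the test configuration. Up to sign and an additive constant, $\partial_t\Phi$ is the Hamiltonian of the circle action, so we may take $h=\partial_t\Phi$. By \cite[Thm.~7]{Lah19}, the limit
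\begin{equation}\label{slope}
\cF(\cX,\cA)=\lim_{t\to\infty}\cM(\phi_t)/t
\end{equation}
exists and is the $(\vv,\ww)$-Futaki invariant, up to a fixed positive factor which we drop.

\begin{lem}\label{l:law}
For $\ell\in\Aff$, the functions $\eta((t\ell)\cdot\phi_t)/t$, $t\ge1$, are uniformly bounded. Their laws under $\nu_0$ converge to the law of $h+\ell(m_\Omega)$ on $X_0$.
\end{lem}

\begin{proof}
The path $\chi_t=(t\ell)\cdot\phi_t$ is a smooth subgeodesic. The law of $\dot\chi_t$ under $\nu_{\chi_t}$ is that of $h+\ell(m_\Omega)$ on $X_\tau$, which converges to the law on $X_0$. In particular, $\frac d{dt}E_\vv(\chi_t)$ and $E_\vv(\chi_t)/t$ have the same limit.

Comparing the geodesic from $0$ to $\chi_t$ with $s\mapsto\chi_{st}-(1-s)\sup\chi_0$ gives $\theta(\chi_t)\le t\dot\chi_t+C$. The means of the two sides differ by $o(t)$. Hence $\theta(\chi_t)/t-\dot\chi_t\to0$ in $L^1(\nu_{\chi_t})$, and Lemma \ref{l:tangent}(i) concludes.
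\end{proof}

Changing $\Omega$ changes $\phi_t$ by a bounded amount, so the norms in the Introduction do not depend on $\Omega$. The rest of this section proves the following theorem.

\begin{thm}\label{t:approx}
Let $(u_t)$ be a geodesic ray in $\cE$ with $u_0=0$, $u_t\le0$ and $\cM(u_t)\le\mu t$. For every $\eps>0$, there are a test configuration $(\cX,\cA)$ with potential $(\phi_t)$, an integer $d\ge1$ and $\lambda\in\R$ with the following properties. We have $\cF(\cX,\cA)\le d(\mu+\eps)$, and $\tilde\phi_t=\phi_{t/d}-\lambda t$ satisfies, for large $t$,
\[
u_t-\eps t\le\tilde\phi_t\le\eps t,\qquad d_1(\tilde\phi_t,u_t)\le\eps t.
\]
If $\alpha/2\pi$ is rational, $\cA/2\pi$ can be chosen rational.
\end{thm}

\subsection{Models}
A \emph{model} is a compact manifold $\cX$ with a $\G$-equivariant morphism to $X\times\PP^1$ which is an isomorphism over $\tau\ne0$, such that $X_0$ has simple normal crossing support and supports a relatively ample divisor. We do not require $X_0$ to be reduced. By equivariant principalization, finitely many invariant ideals cosupported on $X_0$ become principal on some model dominating $\cX$.

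Let $s_i$ be defining sections of the components of $X_0$, with invariant norms. A \emph{model function} is an invariant function near $X_0$ of the form $\sum c_i\log|s_i|^2+(\text{smooth})$, with $c_i\in\R$. We write $f_t$ for the restriction of $f$ to $X_\tau\cong X$. A \emph{model potential} is a model function $\phi$ with $\omega+dd^c\phi\ge0$ off $X_0$ and $\phi_t\in\cK$ for large $t$.

Adding to $\log(1+|\tau|^{-2})$ a small multiple of a potential of the relatively ample divisor, we get a global model function $\Phi$ such that $\Omega=\omega+dd^c\Phi$ extends to a K\"ahler form on $\cX$. Since $\Phi$ is increasing in $t$, we may assume $\Phi\ge0$. Define the model function $f^\cX$ by
\[
\mathcal V^\cX:=\prod_i|s_i|^{-2}\,\Omega^{n+1}=e^{f^\cX}\omega^{[n]}\,dt\,d\vartheta .
\]
If $\cY$ dominates $\cX$ and $\Theta\ge0$ is a smooth $(1,1)$-form on $\cX$, then near $X_0$
\begin{equation}\label{f}
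f^\cX\ge-C,\qquad f^\cY\ge f^\cX-C,\qquad\Theta^n|_{X_\tau}\le Ce^{f^\cX_t}\omega^n,\qquad\int e^{f^\cX_t}\omega^{[n]}=O(t^n).
\end{equation}
Indeed, logarithmic forms pull back to logarithmic forms, $d\tau/\tau$ is logarithmic, and the last bound is computed in coordinates in which $\tau$ is a monomial.

Put $N^\cX_t(u)=\cG(u)+\int f^\cX_t\,d\nu_u$.

\begin{lem}\label{l:N}
For large $t$ and all $u\in\cE$, we have $N_t^\cX(u)\le\cM(u)+C\log t$. If $\phi$ is a model potential on $\cX$, then $\cM(\phi_t)=N^\cX_t(\phi_t)+O(\log t)$. If $u,u'$ are within distance $C_1t$ of $0$, then
\[
|N^\cX_t(u)-N^\cX_t(u')|\le C(\cX,C_1)\,d_1(u,u')^\gamma t^{1-\gamma}.
\]
\end{lem}

\begin{proof}
The first two claims follow from \eqref{f} and Jensen's inequality
\begin{equation}\label{jensen}
\int f\,d\nu_u\le\cH(u)+\log\int e^f\omega^{[n]}.
\end{equation}
For the third we may assume $u,u'\in\cK$. Write $f^\cX=C(\Phi'-\Phi)$, where $\omega+dd^c\Phi'$ is also K\"ahler near $X_0$. Along the affine segment $u^s$ from $u$ to $u'$,
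\[
\frac d{ds}\int f^\cX_t\,d\nu_{u^s}=\int(u'-u)L_{u^s}f^\cX_t\,d\nu_{u^s},\qquad|L_{u^s}f^\cX_t|\le C\big(1+\tr_{u^s}(\omega_{\Phi_t}+\omega_{\Phi'_t})\big).
\]
Now apply (P2).
\end{proof}

\subsection{Control of the entropy}
The next proposition supplements Demailly's approximation $\psi_m$ by a second quasi-psh function which controls its fibrewise volume. It is proved in Appendix \ref{s:bergman}.

\begin{prop}\label{p:bergman}
Let $\cX$ be a model, and let $U$ be an invariant $\omega$-psh function on $\{|\tau|<1\}\subset\cX$ with zero Lelong numbers off $X_0$. There is $C_0$ with the following property. For every integer $m\ge1$, with $\delta=C_0/m$, there are invariant $(\omega+\delta\Omega)$-psh functions $\psi_m\le\psi_m'$ on $\{|\tau|<1/2\}$ such that, near $X_0$:
\begin{enumerate}
\item $\psi_m\ge U-C_m$, and $e^{m(\psi_m-U)}\Omega^{n+1}$ has finite mass;
\item $\omega+\delta\Omega+dd^c\psi_m\ge\Omega/m$, and $\psi_m$ is a model function on every model $\cY$ over $\cX$ on which the multiplier ideal $\mathcal J(mU)$ is principal;
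\item for such $\cY$, the function $g=(n+1)m(\psi'_m-\psi_m)$ satisfies
\[
(\omega+\delta\Omega+dd^c\psi_m)^n|_{X_\tau}\le C_m\,e^{g+f^\cX}\omega^n,\qquad g\le f^\cY-f^\cX+C_m .
\]
\end{enumerate}
\end{prop}

We first approximate the ray with an error in the slope that is bounded independently of the ray. Rescaling will then remove the error.

\begin{prop}\label{p:coarse}
Let $K=4(n+1)^2\sup\vv/\inf\vv+1$. For $(u_t)$ as in Theorem \ref{t:approx} and $\eps>0$, there is a model potential $\phi$ with $u_t-O(1)\le\phi_t\le\eps t+O(1)$ and
\[
\limsup_{t\to\infty}\frac{d_1(\phi_t,u_t)}t\le\eps,\qquad\liminf_{t\to\infty}\frac{\cM(\phi_t)}t\le\mu+K.
\]
\end{prop}

\begin{proof}
Fix an ultrafilter on $[1,\infty)$ converging to $\infty$, and write $\langle a\rangle$ for the limit of $a(t)/t$ along it. Since $\cH(u_t)\le Ct$ for large $t$, \eqref{f} and \eqref{jensen} show that $\langle\int f^\cX_td\nu_{u_t}\rangle$ is bounded above over all models. Choose $\cX$ within $1$ of the supremum. Then
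\begin{equation}\label{opt}
\slope{\int(f^\cW_t-f^\cX_t)\,d\nu_{u_t}}\le1\qquad\text{for every model }\cW.
\end{equation}
From now on $\cX$ is fixed, constants $C$ do not depend on $m$ or $t$, and $O(1)$ means bounded in $t$ for fixed $m$.

The function $U(x,\tau)=u_t(x)\le0$ extends to an $\omega$-psh function across $X_0$. Its Lelong numbers off $X_0$ vanish, because those of the finite energy functions $u_t$ do. Apply Proposition \ref{p:bergman} with $m\ge C_0$, and put
\[
\phi=\frac{\psi_m+\delta\Phi}{1+\delta},\qquad\phi'=\frac{\psi'_m+\delta\Phi}{1+\delta},\qquad u^\delta=\frac{U+\delta\Phi}{1+\delta}.
\]
These are subgeodesics, and $\phi$ is a model potential. Since $\Phi\ge0\ge U$,
\begin{equation}\label{order}
u_t\le u^\delta_t\le\phi_t+O(1)\le\phi'_t+O(1)\le Ct/m+O(1).
\end{equation}
So all these potentials are within $Ct+O(1)$ of $0$. From \eqref{E}, \eqref{order} and (P2) we get
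\begin{equation}\label{dist}
d_1(\phi_t,u_t)\le E(\phi_t)-E(u_t)+O(1)\le C\int(\psi_m-U)_t\,d\nu_{u_t}+\frac{Ct}m+O(1),
\end{equation}
and likewise for $\phi'$ and $\psi_m'$.

\emph{Step 1: convergence of the rays.} We have $|\tau|^2\mathcal V^\cX\le C\Omega^{n+1}$. By Proposition \ref{p:bergman}(i),
\begin{equation}\label{int}
e^{m(\psi_m-U)-2t}\,\mathcal V^\cX\quad\text{has finite mass near }X_0.
\end{equation}
Hence $\int e^{m(\psi_m-U)_t}\omega^{[n]}\le e^{2t}$ along a sequence $t\to\infty$. Along it, \eqref{jensen} gives $\int(\psi_m-U)_td\nu_{u_t}\le Ct/m$. The function $E(\phi_t)-E(u_t)$ is convex, so its quotient by $t$ has a limit. Thus \eqref{dist} gives
\begin{equation}\label{conv}
\limsup_{t\to\infty}d_1(\phi_t,u_t)/t\le C/m.
\end{equation}
Since $\psi_m-U\le(1+\delta)(\phi-U)$, it follows from (P2) that
\begin{equation}\label{conv2}
\slope{\int(\psi_m-U)_t\,d\nu_{u_t}}\le Cm^{-\gamma}.
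\end{equation}

\emph{Step 2: a universal bound.} Let $k>m$, and let $\cW$ be a model over $\cX$ on which $\mathcal J(mU)$ and $\mathcal J(kU)$ are principal. Then
\[
m(\psi_m-\psi_k)-2t+f^\cX-f^\cW
\]
is a model function on $\cW$. By \eqref{int} and $\psi_k\ge U-C_k$, its exponential is integrable against $\mathcal V^\cW$. So its coefficients $c_i$ are positive, and it is bounded above. Integrate against $\nu_{u_t}$, use \eqref{opt}, and apply \eqref{conv2} to $\psi_k$. Letting $k\to\infty$, we get $m\langle\int(\psi_m-U)_td\nu_{u_t}\rangle\le3$.

By Proposition \ref{p:bergman}(iii) and \eqref{opt}, also $\langle\int g_t\,d\nu_{u_t}\rangle\le1$. Therefore
\begin{equation}\label{four}
m\slope{\int(\psi'_m-U)_t\,d\nu_{u_t}}\le4.
\end{equation}
By \eqref{dist} for $\phi'$, this gives $\langle d_1(\phi'_t,u_t)\rangle\le C/m$.

\emph{Step 3: the entropy of $\phi$.} By Proposition \ref{p:bergman}(iii),
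\begin{equation}\label{Mphi}
\cM(\phi_t)\le N^\cX_t(\phi_t)+(\sup\vv)\int g_t\,\omega_{\phi_t}^{[n]}+O(1).
\end{equation}
We drop the index $t$. Note that $g=(n+1)m(1+\delta)(\phi'-\phi)\ge0$. Use first the equality in \eqref{E}, then \eqref{order}, and then the inequality in \eqref{E}:
\begin{align*}
\frac1{(n+1)^2}\int g\,\omega_\phi^{[n]}
&\le m(1+\delta)\big(E(\phi')-E(\phi)\big)\\
&\le m(1+\delta)\big(E(\phi')-E(u^\delta)\big)+O(1)\\
&\le m\int(\psi'_m-U)\,\omega_{u^\delta}^{[n]}+O(1).
\end{align*}
The last integrand is bounded below, and
\[
\omega_{u^\delta}^{[n]}\le\omega_u^{[n]}+\frac Cm\sum_{j\ge1}\omega_\Phi^j\wedge\omega_u^{n-j}.
\]
By \eqref{four}, the first term contributes at most $4/\inf\vv$ to the slope. Since $|\psi'_m-U|\le2|\phi'-u|+\delta|\Phi-u|$, (P2) and Step 2 show that the other terms contribute at most $Cm^{-\gamma}$.

Finally, $\langle N^\cX_t(\phi_t)\rangle\le\mu+Cm^{-\gamma}$ by Lemma \ref{l:N} and \eqref{conv}. So \eqref{Mphi} gives $\langle\cM(\phi_t)\rangle\le\mu+K-1+Cm^{-\gamma}$. Take $m$ large.
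\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
Choose an integer $d'>2K/\eps$. Apply Proposition \ref{p:coarse} to the ray $(u_{d't})$, with $d'\mu$ in place of $\mu$ and $\eps/2$ in place of $\eps$. We get a model potential $\phi^0$ on a model $\cY$, whose slope, divided by $d'$, is less than $\mu+\eps/2$.

By semistable reduction \cite{KKMS} (compare \cite[Prop.~2.23]{DR}), after a base change of some degree $d''$ and normalization, $\cY$ has a projective toroidal modification $\cZ$ which is smooth with reduced normal crossing central fibre. A toroidal modification is equivariant for any connected group preserving the boundary. So $\cZ$ is a model, and $\phi^0_{d''t}$ is a model potential on it. Put $d=d'd''$.

For $t_0$ and then $A$ large, and a suitable constant $C$, the function $\phi^0_{d''t}+At-C$ is less than $-1$ near $t=t_0$ and greater than $1$ for $t\ge t_0+1$. Take its regularized maximum with $0$, and extend by $0$ to $t\le t_0$. This gives a global model function $\phi^1$ with $\omega+dd^c\phi^1\ge0$.

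For small $\kappa>0$, the function $\phi=(1-\kappa)\phi^1+\kappa\Phi^\cZ$ defines a K\"ahler form on $\cZ$, where $\Phi^\cZ$ is the function $\Phi$ of the model $\cZ$. So it defines a test configuration. An arbitrarily small change of the coefficients $c_i$ of $\phi$ makes them rational and keeps the form K\"ahler; this gives the last assertion of the theorem.

We have $|\phi_t-\phi^1_t|\le C\kappa t$. By Lemma \ref{l:N} on $\cZ$, it follows that $|\cM(\phi_t)-\cM(\phi^1_t)|\le C\kappa^\gamma t+O(\log t)$. In view of \eqref{slope}, all the required inequalities hold for small $\kappa$, with $\lambda=A/d$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s:proofs}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Take any invariant metric in $\alpha$ as the base point $\omega$. For a test configuration with potential $(\phi_t)$ and $\lambda\in\R$, \eqref{sub} gives
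\[
\cM(\phi_t)\ge-\|R(\omega)\|_p\,\|\eta(\phi_t)-\lambda t\|_q .
\]
For $q<\infty$, Lemma \ref{l:law} yields $\cF(\cX,\cA)\ge-\|R(\omega)\|_p\|(\cX,\cA)\|_q$. Letting $q\to\infty$ gives the same for $p=1$. This proves one inequality, and the assertion on norm zero.

For the other inequality, let $c$ be the right-hand side, so that $\cF\ge-c\|\cdot\|_q$ on all test configurations. Fix $c_1>c$. We claim that there are a finite $r\in[1,q]$ and a constant $C$ with
\begin{equation}\label{claim}
\cM(\phi)\ge-c_1\|\eta(\phi)\|_r-C\qquad(\phi\in\cK).
\end{equation}
Given this, Proposition \ref{p:degree} provides, for every $c'>c_1$, a metric with $\|R\|_p\le\|R\|_{r'}<c'$, and the theorem follows.

If \eqref{claim} fails, there are $\phi_j$ with $\cM(\phi_j)<-c_1D_j-j$, where $D_j=\|\eta(\phi_j)\|_{\min(q,j)}$. By \eqref{sub}, $D_j\to\infty$. Lemma \ref{l:ray} gives a ray $(u_t)$ with $\cM(u_t)\le-c_1t$. The function $\eta=\eta(u_1)$ is an $L^1$ limit of $\eta(\phi_j)/D_j$, so $\|\eta\|_q\le1$ by Fatou's lemma.

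Let $a=\operatorname{ess\,sup}\eta$. By Lemma \ref{l:tangent}(iii), Theorem \ref{t:approx} applies to the ray $u_t-at$. For large $t$, the functions $\zeta_t=\eta(\tilde\phi_t)/t+a$ satisfy
\[
\eta-\eps\le\zeta_t\le a+\eps,\qquad\|\zeta_t-\eta\|_1\le C\eps .
\]
Hence $\|\zeta_t\|_q\le1+o(1)$ as $\eps\to0$, uniformly in large $t$. For $q<\infty$ this is dominated convergence, and for $q=\infty$ it follows from the pointwise bounds. By Lemma \ref{l:law}, $\|(\cX,\cA)\|_q\le d(1+o(1))$, while $\cF(\cX,\cA)\le d(\eps-c_1)$. For small $\eps$ this contradicts $c_1>c$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Both conditions will be compared with coercivity:
\begin{equation}\label{coer}
\cM\ge\delta'd_\T-C\quad\text{on }\cK,\quad\text{for some }\delta'>0.
\end{equation}

(i)$\Rightarrow$(ii). When $\ww>0$, a solution of \eqref{main} is $(\vv,\ww)$-extremal, and \cite[Thm.~1]{AJL} states that \eqref{coer} then holds, as $\T$ is maximal. For general $\ww$, take the product with a round $\PP^1$ of large scalar curvature $\kappa$. The product metric is $(\vv,\ww+\kappa\vv)$-cscK, and $\ww+\kappa\vv>0$. Restricting coercivity on $X\times\PP^1$ to potentials pulled back from $X$ gives \eqref{coer}. (The same product reduces the invariance of a solution under a maximal torus to \cite[Cor.~B.1]{Lah19}.)

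Let $(\phi_t)$ be the potential of a test configuration. Choose $\ell_t\in\Aff$ with $d_1(0,\ell_t\cdot\phi_t)\le d_\T(\phi_t)+1$. By \eqref{orbit}, $\ell_t=O(t)$, so $\ell_t/t\to\ell$ along a sequence $t\to\infty$. Along it, again by \eqref{orbit}, $d_\T(\phi_t)\ge d_1(0,(t\ell)\cdot\phi_t)-o(t)$. Now \eqref{coer} and Lemmas \ref{l:tangent}(ii) and \ref{l:law} give
\[
\cF(\cX,\cA)\ge\frac{\delta'}{\sup\vv}\,\|h+\ell(m_\Omega)\|_{L^1(X_0)}\ge\frac{\delta'}{\sup\vv}\,\|(\cX,\cA)\|_\T .
\]

(ii)$\Rightarrow$(i). By Theorem \ref{thm1}, $\inf\|R\|_\infty=0$. The integrals $\int\ell(m_\phi)R(\phi)d\nu_\phi$ do not depend on $\phi$ \cite[\S6]{Lah19}, so they vanish. Hence $\cM$ is $\Aff$-invariant.

Suppose that \eqref{coer} fails. Then there are $\phi_j$ with $\cM(\phi_j)<d_\T(\phi_j)/j-j$, and we may assume $D_j:=d_1(0,\phi_j)\le d_\T(\phi_j)+1$. By \eqref{sub}, $D_j\to\infty$. Since $d_\T$ is $1$-Lipschitz, the ray of Lemma \ref{l:ray} satisfies $d_\T(u_t)\ge t-1$ and $\cM(u_t)\le0$. After subtracting a linear function of $t$, we apply Theorem \ref{t:approx}. It gives a test configuration with $\cF\le d\eps$ and $d_\T(\phi_t)\ge(1-\eps)d\cdot t-1$ for large $t$. By Lemma \ref{l:law}, $\|(\cX,\cA)\|_\T\ge(\inf\vv)(1-\eps)d$. For small $\eps$ this contradicts (ii), so \eqref{coer} holds.

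Now apply Proposition \ref{p:degree} with $r=1$, $c=0$ and $c'=1/j$. We get $\phi_j$ with $\|R(\phi_j)\|_\infty<1/j$ and $\cM(\phi_j)\le1$. Both conditions are $\Aff$-invariant, so by \eqref{coer} we may assume that $d_1(0,\phi_j)$ is bounded. Then $\sup\phi_j$ and $\cH(\phi_j)$ are bounded. By \eqref{R} and Proposition \ref{p:apriori}, a subsequence converges in $C^3$ to a K\"ahler potential, and $F_{\phi_j}$ converges in $C^1$. The limit is a weak solution of $R=0$, and it is smooth by elliptic regularity.
\end{proof}

\section{A K-stable toric surface without cscK metrics}\label{s:toric}

Let $P\subset\R^2$ be a convex polygon with rational normals, $d\sigma$ the lattice measure on $\partial P$, and $A_P=2\sigma(\partial P)/|P|$. Put
\[
\cL_P(f)=2\int_{\partial P}f\,d\sigma-A_P\int_Pf\,dp,\qquad G_P(\ell)=\cL_P(\max(\ell,0)).
\]
We call $P$ \emph{balanced} if $\cL_P$ vanishes on affine functions. This holds if $P=-P$, and it implies $G_P(\ell)=G_P(-\ell)$. We call $\ell\in\Aff$ a \emph{chord} if the line $\{\ell=0\}$ meets the interior of $P$.

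If $P$ is Delzant and the corresponding class contains a cscK metric, then $G_P>0$ on all chords \cite{Do02}. Indeed, the metric can be taken toric, and $G_P(\ell)$ is then the integral over the chord of the inverse Hessian of the symplectic potential, evaluated on $d\ell$. We shall find a polygon on which $G_P$ vanishes only at chords of irrational slope. The following reduction to chords is Donaldson's argument \cite{Do02}.

\begin{lem}\label{l:toric}
Let $P$ be a balanced Delzant polygon. Suppose that $G_P\ge0$ on all chords, and that $G_P>0$ on chords of rational slope. Then $\cF\ge0$ on every test configuration, with equality only for products.
\end{lem}

\begin{proof}
A test configuration is a toric threefold. Its polytope is $\{0\le p'\le C-f(p)\}$, for a convex piecewise affine $f$ with integral slopes. It is a product if $f$ is affine, and $\cF$ is a positive multiple of $\cL_P(f)$ \cite[\S9]{Lah19}.

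Let $\hat f\ge f$ be the largest convex function with the same boundary values. It is piecewise affine without interior vertices, so it is an affine function plus a sum $\sum\max(\ell_i,0)$ over chords. Thus
\[
\cL_P(f)=\sum G_P(\ell_i)+A_P\int_P(\hat f-f)\,dp\ge0.
\]
If equality holds, then $f=\hat f$. So the $\ell_i$ have rational slopes, and the sum is empty.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
For $A\in\R$ and an open set $D$, define $\Gamma(P,A,D)\in\Aff^*\cong\R^3$ by
\[
\Gamma(P,A,D)(f)=2\int_{\partial P\cap D}f\,d\sigma-A\int_{P\cap D}f\,dp .
\]
On chords, $G_P$ is $C^1$, and its differential at $\ell$ is $\Gamma(P,A_P,\{\ell>0\})$.

\emph{Step 1: thin caps.} Consider polygons with normals in a fixed finite set and with $A_P$ bounded. If $D$ is a half-plane, the area of the cap $P\cap D$ is at most its width times $C\sigma(\partial P\cap D)$. So $\Gamma(P,A_P,D)(1)>0$ for all sufficiently thin caps. Integrating over parallel caps, $G_P>0$ on the chords which cut them off.

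The remaining chords, normalized by $|d\ell|=1$, form a compact set. Hence positivity of $G_P$ on all chords is an open condition on balanced polygons, even if some edges are allowed to shrink to points. At a boundary point of this open set, $G_P$ is nonnegative and vanishes on some chord.

\emph{Step 2: a family of polygons.} The square $S=[-1,1]^2$ corresponds to a cscK class, so $G_S>0$ on chords. Let $S'$ be the hexagon with vertices $(\pm1,\pm1)$ and $(0,\pm(1+\frac N{N+1}))$. Its slanted edges have lattice length $1/(N+1)$, so $G_{S'}(p_2-1)\to-4/9$ as $N\to\infty$. Fix $N$ for which this number is negative.

Choose a Delzant polygon $P_*=-P_*$ whose fan refines those of $S$ and $S'$. It has $k\ge8$ vertices. For small $\delta>0$, the polygons $P_s=(1-s)S+sS'+\delta P_*$, $0\le s\le1$, are symmetric and Delzant, with the same fan. Moreover $G_{P_0}>0$ on chords, and $G_{P_1}$ takes a negative value.

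Let $P_{s,\eps}$, with $\eps\in(0,\eps_0)^k$, be obtained by blowing up each vertex $x_i$ of $P_s$, so that the new edge has lattice length $\eps_i$. This shortens the boundary by $\eps_i$ and changes the area by $O(\eps_i^2)$. Thus
\begin{equation}\label{ev}
\frac{\partial}{\partial\eps_i}\Gamma(P_{s,\eps},A,D)=-2\,\mathrm{ev}_{x_i}+O(\eps_0)
\end{equation}
if the $i$-th cut lies inside $D$, and the derivative is zero if it lies outside $\bar D$.

The evaluations $\mathrm{ev}_{x_i}$ span $\Aff^*$. So, for small $\eps_0$, the set
\[
Z=\{(s,\eps,A):0<s<1,\ \Gamma(P_{s,\eps},A,\R^2)=0\}
\]
of balanced polygons is a manifold of dimension $k-1$. The symmetric polygons with all $\eps_i=\eps_0/2$ form a curve in $Z$. It joins the open set $Z_+$ where $G>0$ on all chords to the open set $Z_-$ where $G$ takes a negative value.

\emph{Step 3: a fixed slope imposes two conditions.} Fix a linear function $\ell_0\neq0$. Let $B(\ell_0)$ be the semialgebraic set of $(s,\eps,A,c)$ such that $\ell_0-c$ is a chord and
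\[
\Gamma(P_{s,\eps},A,D_+)=\Gamma(P_{s,\eps},A,D_-)=0,\qquad D_\pm=\{\pm(\ell_0-c)>0\}.
\]
We claim that $\dim B(\ell_0)\le k-3$, if $\eps_0$ is small enough, independently of $\ell_0$. There are $k+3$ variables. So it suffices to find, at each solution, five variables $\eps_i$, with cuts away from the chord, which together with $A$ give an invertible Jacobian for these six equations.

By Step 1 and compactness, it is enough to check this in the limit $\eps=0$. Each of $D_\pm$ then contains at least two vertices of $P_s$. Otherwise $P_s\cap D_\pm$ would be a triangle. The affine function equal to $1$ at its apex and $0$ on the chord has mean $1/2$ on the two other sides and mean $1/3$ on the triangle, contradicting $\Gamma=0$.

As $k\ge8$, one side, say $D_+$, contains three vertices $x_1,x_2,x_3$. Choose adjacent vertices $x_4,x_5$ in $D_-$. By \eqref{ev}, the six partial derivatives are non-zero multiples of
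\[
(\mathrm{ev}_{x_i},0)\ \ (i=1,2,3),\qquad(0,\mathrm{ev}_{x_j})\ \ (j=4,5),\qquad\Big(\int_{P_s\cap D_+},\int_{P_s\cap D_-}\Big).
\]
They are independent, because the barycentre of $P_s\cap D_-$ is not on the line $x_4x_5$. This proves the claim.

\emph{Step 4: conclusion.} For rational $\ell_0$, the projections of the sets $B(\ell_0)$ form a countable union of submanifolds of $Z$ of codimension at least two. By transversality, some path in $Z$ from $Z_+$ to $Z_-$ avoids them all. Let $P$ be the polygon at which the path first leaves $Z_+$. By Step 1, $G_P$ is nonnegative and vanishes on some chord, so the class of $P$ has no cscK metric.

Every chord on which $G_P$ vanishes is a critical point of $G_P$. As $P$ is balanced, it solves the six equations of Step 3, so its slope is irrational. Lemma \ref{l:toric} applies.
\end{proof}

\appendix

\section{A priori estimates}\label{s:apriori}

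We prove Proposition \ref{p:apriori}. The scheme is that of Chen--Cheng \cite{CC} and of its weighted versions \cite{DJL,HL}. The use of $|m_\phi|^2$ to avoid log-concavity of $\vv$ is mentioned in the introduction of \cite{JP}, where a different proof is given. We write $L$, $F$, $\nu$, $m$ without the index $\phi$, and put $\sigma=\tr_\omega\omega_\phi$ and $\sigma'=\tr_\phi\omega$. Norms are taken with respect to $\omega_\phi$ unless indicated. Since momentum maps take values in $\mathrm P$, we have $L\psi=\tr_\phi\omega_\psi-\sigma'+O(1)$ for all $\psi\in\cK$.

\subsection{The uniform estimate}
Normalize $\sup\phi=0$. Choose $a>0$ such that $\int e^{-2a\psi}\omega^n\le C$ for all $\omega$-psh $\psi$ with $\sup\psi=0$. By Yau's theorem, there are $\psi,\rho\in\cK$ with supremum zero and
\[
\omega_\psi^n=c_1\sqrt{1+F^2}\,e^F\omega^n,\qquad\omega_\rho^n=c_2e^{-a\phi}\omega^n .
\]
The constants $c_1,c_2$ are bounded above and away from zero; for $c_1$ we use $\cH(\phi)\le K$. By Ko\l odziej's theorem \cite{Kol}, a normalized potential whose volume density is bounded in $L^2$ is uniformly bounded. This applies to $\rho$.

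Put $H=F+\frac a2\psi+\rho-A\phi$, with $A=K+a+1$. The inequality of arithmetic and geometric means gives
\[
LH\ge\tfrac a2\tr_\phi\omega_\psi+\tr_\phi\omega_\rho-C\ge c(1+F^2)^{1/2n}+c\,e^{-(a\phi+F)/n}-C.
\]
At a maximum of $H$, this bounds first $|F|$ and then $-\phi$. Hence $H\le C$, and so $F\le C-\frac a2\psi$. Therefore $e^F$ is bounded in $L^4$. By Ko\l odziej's theorem, $\phi$ and $\psi$ are bounded, and then $F\le C$. This proves the first assertion.

From now on assume also the upper bound on $LF$. The function $Y=-F-(K'+1)\phi$ satisfies $LY\ge\sigma'-C$. At its maximum, $\sigma'\le C$, so $F\ge-C$ there. Thus $F$ and $Y$ are bounded. In particular $\sigma,\sigma'\ge c$, $\sigma'\le C\sigma^{n-1}$ and $\sigma\le C\sigma'^{\,n-1}$.

\subsection{Integral bounds for the Laplacian}
Let $m^i$ be the components of $m$. Their gradients $V_i$ are fixed holomorphic vector fields. Put $Q=\sum|dm^i|^2\le C\sigma$ and $y=\log\vv(m)$. We have
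\[
Lm^i=V_iF+O(1),\qquad\Delta_\omega m^i=\tr_\omega\cL_{V_i}\omega_\phi=V_i\sigma+O(\sigma),\qquad|df|_\omega^2\le\sigma|df|^2 .
\]
Hence $\Delta_\omega y=\langle dy,d\sigma\rangle+O(\sigma+\sigma Q)$. The Aubin--Yau inequality $\Delta_\phi\log\sigma\ge\sigma^{-1}\Delta_\omega(F-y)-C\sigma'$ now gives
\begin{equation}\label{AY}
L\log\sigma\ge\sigma^{-1}\Delta_\omega F-C(\sigma'+Q)\ge-\sigma^{-1}\Delta_\omega Y-C(\sigma'+Q).
\end{equation}
Moreover,
\[
L|m|^2\ge Q-C|dF|^2-C,\qquad LF^2\ge2|dF|^2-C\sigma',\qquad Le^Y\ge c(\sigma'+|dY|^2)-C.
\]
Choose $A_1$ and then $A_2$ large, and put $B=A_1|m|^2+A_2F^2$. For all large $\kappa$, the function $W=\log\sigma+B+\kappa e^Y$ satisfies
\[
LW\ge-\sigma^{-1}\Delta_\omega Y+Q+|dF|^2+c\kappa|dY|^2+\sigma'-C_\kappa .
\]
Let $p\ge1$. Multiply by $e^{pW}\nu$ and integrate by parts. Since $\sigma^{-1}e^{pW}\nu=e^{(p-1)W+B+\kappa e^Y+F}\omega^{[n]}$, we get
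\begin{align*}
\int e^{pW}&\big(p|dW|^2+Q+|dF|^2+c\kappa|dY|^2+\sigma'-C_\kappa\big)d\nu\\
&\le-\int e^{pW}\sigma^{-1}\big\langle d\big((p-1)W+B+\kappa e^Y+F\big),dY\big\rangle_\omega d\nu\\
&\le\int e^{pW}\big((p-1)|dW|+|dB|+|dF|\big)|dY|\,d\nu .
\end{align*}
In the last line we dropped the term containing $\kappa e^Y$, which has the favourable sign. Now $|dB|\le C(Q^{1/2}+|dF|)$, with $C$ independent of $\kappa$. For $\kappa$ large in terms of $p$, the left-hand side absorbs the right-hand side, and we obtain $\int\sigma^p\sigma'd\nu\le C_p\int\sigma^pd\nu$. As $\sigma\le C\sigma'^{\,n-1}$, it follows that $\|\sigma\|_{L^p}\le C_p$ for every $p<\infty$.

\subsection{Higher order estimates}
Write $(1,1)$-forms as $2i\,a_{j\bar k}dz^j\wedge d\bar z^k$, and use a unitary frame for $\omega_\phi$. Let $r_{j\bar k}$ be the coefficients of $2\Ric(\omega)$. Those of $2\Ric(\omega_\phi)$ are $r_{j\bar k}-F_{j\bar k}+y_{j\bar k}$. Bochner's formula for $L=\Delta_\phi+\langle dy,d\cdot\rangle$ is therefore
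\[
L|dF|^2=|F_{jk}|^2+|F_{j\bar k}|^2+2\langle dLF,dF\rangle+(r_{j\bar k}-F_{j\bar k})F_kF_{\bar j}-\mathrm{Re}(y_{jk}F_{\bar j}F_{\bar k}).
\]
The $m^i$ are Killing potentials, so $m^i_{jk}=0$ and $|y_{jk}|\le CQ\le C\sigma$. Multiplying $|dF|^2$ by $e^{F/2}$ cancels the term $F_{j\bar k}F_kF_{\bar j}$ and completes a square:
\[
e^{-F/2}L\big(e^{F/2}|dF|^2\big)\ge\big|F_{jk}+\tfrac12F_jF_k\big|^2+|F_{j\bar k}|^2+2\langle dLF,dF\rangle-C\sigma^n|dF|^2 .
\]
By \eqref{AY}, $L\sigma\ge-\sigma|F_{j\bar k}|-C\sigma^{n+1}$. So $Z=e^{F/2}|dF|^2+\sigma$ satisfies
\[
LZ\ge2e^{F/2}\langle dLF,dF\rangle-C\sigma^nZ .
\]
Multiply by $Z^{q-1}\nu$, with $q\ge2$, and integrate by parts so as to remove the derivative from $LF$. Using $|LF|\le C\sigma^n$ and $|dF|^2\le CZ$, we find
\[
\int|dZ^{q/2}|^2d\nu\le Cq^2\int\sigma^{2n}Z^qd\nu .
\]
Choose $r<2<s$ with $s<r^*=2nr/(2n-r)$. The $L^p$ bounds on $\sigma$, H\"older's inequality and the Sobolev inequality of $\omega$ give $\|Z^{q/2}\|_{r^*}\le Cq\|Z^{q/2}\|_s$. By Moser iteration, $\sup Z\le C\|Z\|_s$, and hence $\sup Z\le C\|Z\|_1$. This is bounded, since $\int|dF|^2d\nu=-\int F\,LF\,d\nu\le C$.

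Thus $\omega_\phi$ is uniformly equivalent to $\omega$, and $F$ and $m$ are uniformly Lipschitz. The equation $\omega_\phi^n=e^{F-y}\omega^n$ and the Evans--Krylov theorem with H\"older right-hand side \cite{Wang} bound $\phi$ in $C^{2,a}$. Linear theory then bounds $F$ in $C^{1,a}$, and $\phi$ in $C^{3,a}$. \qed

\section{Bergman kernels and their Wronskians}\label{s:bergman}

We prove Proposition \ref{p:bergman}. Choose finitely many concentric coordinate balls $B''_i\Subset B'_i\Subset B_i\Subset\{|\tau|<1\}$ in $\cX$, such that the $B''_i$ cover $\{|\tau|\le1/2\}$. Write $\omega=dd^c\rho_i$ near $\bar B_i$. We add to this family all its $\G$-translates. Constants $C,c$ are independent of $m$ and of the indices.

Let $H_i$ be the Hilbert space of holomorphic functions $s$ on $B_i$ with $\int|s|^2e^{-m(U+\rho_i)}\Omega^{n+1}<\infty$. For an orthonormal basis $(s_l)$, put
\[
K_i=\sum_l|s_l|^2,\qquad w_i=\frac1m\log K_i-\rho_i,\qquad\beta_i=dd^c\log K_i .
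\]
We recall from \cite{Dem} the following facts. The Ohsawa--Takegoshi theorem gives $w_i\ge U-C_m$. The space $H_i$ generates the coherent ideal $\mathcal J(mU)$, which is trivial off $X_0$ by Skoda's theorem. If this ideal becomes $\mathcal O(-D)$ on $\cY$, then $K_i$ is $|s_D|^2$ times a smooth positive function there. So $\beta_i$ extends smoothly to $\cY$. Also, $K_i$ is locally comparable to a finite sum of the $|s_l|^2$, so $e^{m(w_i-U)}$ is locally integrable.

\begin{lem}\label{l:compare}
On $(B'_i\cap B'_j)\setminus X_0$ we have
\[
m|w_i-w_j|\le C,\qquad\beta_j+m^2\,d(w_i-w_j)\wedge d^c(w_i-w_j)\le C\beta_i,\qquad\beta_i\ge c\,\Omega .
\]
\end{lem}

\begin{proof}
Let $x$ be a point of this set. On a ball of uniform size about $x$, contained in $B_i\cap B_j$, write $\rho_i-\rho_j=\log|e|^2$ with $e$ holomorphic. Given $s\in H_j$, cut off $e^ms$ to this ball. Correct it on $B_i$ by H\"ormander's theorem, with the weight $m(U+\rho_i)+(n+2)\log|z-x|^2+|z|^2$. We obtain an element of $H_i$ of norm at most $C\|s\|$, with the same $1$-jet at $x$ as $e^ms$. The same holds with $i$ and $j$ exchanged. So any linear form on $1$-jets at $x$ has comparable norms on $H_i$ and on $e^mH_j$.

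Evaluation at $x$ gives the first inequality. For a $(1,0)$-vector $\zeta$ at $x$ and $\lambda\in\mathbb C$, the form $s\mapsto\zeta s-\lambda s(x)$ has squared norm on $H_i$ equal to
\[
K_i\big(|\lambda-\zeta\log K_i|^2+\zeta\bar\zeta\log K_i\big).
\]
On $e^mH_j$ the same formula holds with $|e|^{2m}K_j=e^{m(w_j-w_i)}K_i$ in place of $K_i$. The choice $\lambda=\zeta\log K_i$ gives the second inequality.

For the third, test the same form on $zs$. Here $s$ is a unit vector with $|s(x)|^2=K_i(x)$, and $z$ is an affine function with $z(x)=0$, $|dz|=1$ and $|\zeta z|=|\zeta|$.
\end{proof}

Define $g_i$ on $B_i\setminus X_0$ by $\beta_i^n|_{X_\tau}=e^{g_i+f^\cX}\omega^{[n]}$, and put
\[
w_i'=w_i+\frac{g_i}{(n+1)m}.
\]
By Lemma \ref{l:compare}, $m|w'_i-w'_j|\le C$ on $B_i'\cap B_j'$.

We claim that $w_i'$ is $(\omega+C\Omega/m)$-psh. For $I=(l_0<\dots<l_n)$, consider the Wronskian
\[
W_I=\sum_{k=0}^n(-1)^ks_{l_k}\,ds_{l_0}\wedge\dots\wedge\widehat{ds_{l_k}}\wedge\dots\wedge ds_{l_n}.
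\]
By the Cauchy--Binet formula, $K_i^{n+1}\beta_i^n\,dt\,d\vartheta$ is a constant multiple of $\sum_I|W_I\wedge d\tau/\tau|^2$. Each form $W_I\wedge d\tau/\tau$ has at most simple poles along the components of $X_0$. Dividing by $\mathcal V^\cX$, we see that $K_i^{n+1}e^{g_i}$ is a sum of squared moduli of holomorphic functions, times a smooth positive function independent of $m$. This proves the claim.

We now glue, using the original finite cover. Let $0\le\chi_i\le1$ be supported in $B_i'$ and equal to $1$ on $B_i''$. Let $A$ be large and independent of $m$. Define $\psi$ as the regularized maximum, at scale $1/m$, of the functions $w_i+A\chi_i/m$ on $B_i'$. Define $\psi'$ in the same way from the $w'_i$. By the bounds on the differences, the $i$-th function does not contribute near $\partial B_i'$. So $\psi$ and $\psi'$ are $(\omega+C\Omega/m)$-psh, and on $B_i'$ we have
\begin{equation}\label{glue}
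m|\psi-w_i|\le C,\qquad m|\psi'-w'_i|\le C,\qquad dd^c\psi\le C_m\beta_i .
\end{equation}
For the last bound, note that the regularized maximum commutes with adding a common function. Its Hessian therefore involves only the forms $dd^c(w_j+A\chi_j/m)$ and the differences of the gradients, and Lemma \ref{l:compare} controls both. For the same reason, $\psi-\frac1m\log|s_D|^2$ is smooth on $\cY$.

Lemma \ref{l:compare} covers all translates of the balls. So \eqref{glue} holds uniformly for the $\G$-translates of $\psi$ and $\psi'$, and hence for their averages $\bar\psi$ and $\bar\psi'$. Put $\psi_m=\bar\psi$ and $\psi'_m=\max(\bar\psi,\bar\psi')$, and take $C_0$ large.

Assertions (i) and (ii) follow from the properties of $w_i$ recalled above. By \eqref{glue}, $g=\max(g_i,0)+O(1)$ on $B_i'$, and $\omega+\delta\Omega+dd^c\psi_m\le C_m\beta_i$. This gives the first inequality in (iii). The second follows from \eqref{f}, applied to the smooth form $\beta_i$ on $\cY$. \qed

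\end{document}
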